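\documentclass{amsart}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Pcal}{\mathcal{P}}
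\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Dfr}{\mathfrak{D}}
\newcommand{\Ex}{\mathsf{E}}
\newcommand{\Lh}{\widehat{L}}
\newcommand{\eps}{\varepsilon}

\title[Binary by quaternary forms with a power saving]{Representations of binary by quaternary quadratic forms: a power saving for almost all discriminants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic formula with a power-saving error term for the number of primitive representations of a binary form $q$ by a positive definite quaternary form $Q$. It holds for every $Q$, with polynomial dependence on $Q$, and for every $q$ whose discriminant avoids a fixed set of integers with counting function $O(X^{1-\delta})$. For these discriminants we deduce the local-global principle with a polynomial threshold, and the mixing conjecture of Michel and Venkatesh on class sets of definite quaternion algebras with a polynomial rate, uniformly in the shift. No splitting conditions at fixed primes and no unproved hypotheses are needed. The main ingredients are an amplification by Kneser neighbors and a large sieve inequality for Jacobi theta series of varying level.
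\end{abstract}

\maketitle

\section{Introduction}

Let $q$ and $Q$ be positive definite integral quadratic forms on $\Z^m$ and $\Z^n$, where $m<n$. A \emph{primitive representation} of $q$ by $Q$ is an isometric embedding $\Z^m\to\Z^n$ whose image is a direct summand. Let $r(q,Q)$ be the number of these, and let $r(q,\gen Q)$ be Siegel's weighted average of this number over the genus of $Q$. The average is positive exactly when $q$ is primitively represented over every $\Z_p$. In its quantitative form, the \emph{local-global principle} predicts that, spinor obstructions aside, $r(q,Q)$ is close to $r(q,\gen Q)$ once the least non-zero value $\min(q)$ of $q$ is large.

\subsection{Earlier work}
For $n-m\geq3$ the principle is known in a strong form. After the work of Hsia, Kitaoka and Kneser \cite{HKK} and of Ellenberg and Venkatesh \cite{EV}, it was proved by Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW} with an error term that saves a power of $\min(q)$ and depends polynomially on $\disc(Q)$. When $n-m=2$, the stabilizer of a representation is a torus and unipotent dynamics is not available. The case $m=1$ is due to Duke and Schulze-Pillot \cite{DSP}.

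We consider the next case, $m=2$ and $n=4$. Schulze-Pillot \cite{SP} showed that a positive proportion of the classes of a given discriminant is represented. Kim, Wieser and Yang \cite{KWY1,KWY2} proved the local-global principle for primitive $q$ that satisfy splitting conditions at two fixed primes. Their proof uses measure rigidity. It gives a lower bound for $r(q,Q)$, but neither an asymptotic formula nor an effective threshold. A power saving is available when $\min(q)$ is less than a small power of $\disc(q)$; see \cite[\S3]{KWY2}.

When $\disc(Q)$ is a square, the problem is a version of the mixing conjecture of Michel and Venkatesh \cite{MV}. Khayutin \cite{Kh} proved this conjecture under splitting conditions and a hypothesis on exceptional zeros. Blomer, Brumley and Khayutin \cite{BBK} obtained a logarithmic rate under the generalized Riemann hypothesis. Very recently, K.-S.~Kim \cite{Kim} proved the qualitative conjecture for all discriminants, using a zero-free half-plane for Dirichlet $L$-functions. None of these results gives a polynomial rate.

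\subsection{Representations of binary forms}
From now on $Q$ is quaternary and $q(x,y)=ax^2+bxy+cy^2$. We put $(v,w)=Q(v+w)-Q(v)-Q(w)$ and use the integral normalizations
\[
d=d(Q)=\det\big((e_i,e_j)\big),\qquad D=D(q)=4ac-b^2
\]
of the two discriminants.

\begin{theorem}\label{thm:main}
There exist absolute constants $\delta>0$, $C>1$ and a set $\Ecal\subset\N$ with
\[
\#(\Ecal\cap[1,X])\leq CX^{1-\delta}\qquad(X\geq1)
\]
such that the following holds for all $Q$ and all $q$ with $D(q)\notin\Ecal$. If $q$ is locally primitively represented by $Q$ and $\min(q)\geq Cd^{C}$, then $q$ is primitively represented by $Q$.
\end{theorem}

This is a consequence of the following asymptotic formula. The set $\Ecal$ and the constants $\delta,C$ are the same in all our statements.

\begin{theorem}\label{thm:main2}
For all $Q$, all $q$ with $D=D(q)\notin\Ecal$, and all $\eps>0$,
\[
r(q,Q)=r(q,\gen Q)\Big(1+O_\eps\big(d^{C}(\min(q)^{-1/2+\eps}+D^{-\delta})\big)\Big).
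\]
\end{theorem}

Thus, outside $\Ecal$, the conclusions of \cite{ELMW} persist for $m=2$ and $n=4$. There is no assumption on $Q$, the form $q$ need not be primitive, and all constants are effective. A discriminant $D$ carries about $D^{1/2}$ classes of forms, and the theorem applies to every one of them. This is more than a second moment estimate can give, even an optimal one (see \S\ref{sec:outline}).

We do not reach all discriminants. Some exceptions are unavoidable because of spinor obstructions, but $\Ecal$ may contain many others, and we have no explicit description of it. In particular, Theorem~\ref{thm:main} neither contains nor is contained in the main theorem of \cite{KWY1,KWY2}.

\subsection{The mixing conjecture}
Let $B$ be a definite quaternion algebra over $\Q$ of discriminant $d_B$, and let $\Ocal\subset B$ be a maximal order. Let $\mu$ be the probability measure on the set of right ideal classes of $\Ocal$ that weights each class by the inverse of its number of automorphisms. Let $E\subset B$ be a quadratic field, and let $-D$ be the discriminant of the order $\mathfrak{o}=E\cap\Ocal$. For an invertible $\mathfrak o$-ideal $\mathfrak s$, write $\min(\mathfrak s)$ for the least norm of an integral ideal in its class.

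\begin{theorem}\label{thm:mixing}
If $D\notin\Ecal$, then for every $\mathfrak s$ and all right ideal classes $I,I'$ of $\Ocal$,
\begin{multline*}
\frac{\#\{[\mathfrak a]\in\operatorname{Pic}(\mathfrak o):[\mathfrak{as}\Ocal]=I,\ [\mathfrak a\Ocal]=I'\}}{\#\operatorname{Pic}(\mathfrak o)}\\
=\mu(I)\mu(I')+O_\eps\big(d_B^{C}(\min(\mathfrak s)^{-1/2+\eps}+D^{-\delta})\big).
\end{multline*}
\end{theorem}

\subsection{Notation}
The symbol $\star$ in an exponent stands for an absolute positive constant, which may change from one occurrence to the next. Likewise, $\eps>0$ is arbitrarily small and may change, and implied constants may depend on it. We write $e(x)=e^{2\pi ix}$, $\tau=x+iy$ and $d\mu(\tau)=y^{-2}\,dx\,dy$. The standard fundamental domain of $\SL_2(\Z)$ is $\Fcal$.

\section{Toral periods and ideas of the proof}

\subsection{Equidistribution of toral periods}
Let $L=\Z^4$, $V=L\otimes\Q$, $G=\Orth_Q(\A_f)$ and $\Gamma=\Orth_Q(\Q)$. For $g\in G$, let $gL\subset V$ be the lattice with completion $g\Lh$. For a $\Q$-subgroup $\mathbf H\subset\Orth_Q$ we give $[\mathbf H]=\mathbf H(\Q)\backslash\mathbf H(\A_f)$ its invariant probability measure, and we write $[G]=\Gamma\backslash G$. Put $K_p=\Orth(L_p)$, and let $K(m)\subset\prod_pK_p$ be the principal congruence subgroup of level $m$. We normalize local Haar measures by $\vol(K_p)=1$. Their product differs from the measure on $G$ by the mass of the genus, which lies between an absolute constant and $O(d^\star)$.

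Let $G^+\subset G$ be the image of $\Spin_Q(\A_f)$. For a function $f$ on $[G]$, let $f^\flat$ be its average over $G^+$-orbits. Let $L^2_{00}$ be the space of those $f$ with $f^\flat=0$.

Fix a multiple $h$ of $4d$, and a pair $\iota_0=(v_0,w_0)\in(L/hL)^2$ that is linearly independent modulo each prime dividing $h$. We regard representations of $q$ as pairs $\iota=(v,w)\in V^2$. Let $r(q;g)$ be the number of primitive representations $\iota$ of $q$ by $gL$ with $g^{-1}\iota\equiv\iota_0\bmod h$, and put
\[
R(q)=\int_{[G]}r(q;g)\,dg.
\]

\begin{theorem}\label{thm:periods}
There exist $\delta>0$ and $\Ecal\subset\N$ with $\#(\Ecal\cap[1,X])\ll X^{1-\delta}$ such that, for all $Q,h,\iota_0$, all $g\in G$ and all $q$ with $D=D(q)\notin\Ecal$,
\[
|r(q;g)-R(q)|\ll h^\star\big(\min(q)^{-1/2+\eps}+D^{-\delta}\big)R(q).
\]
\end{theorem}

Theorem~\ref{thm:main2} follows on taking $h=4d$ and $g=1$ and summing over $\iota_0$. It implies Theorem~\ref{thm:main}, because $D\geq\min(q)^2$.

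If $R(q)>0$, let $\nu_q$ be the probability measure $R(q)^{-1}r(q;g)\,dg$ on $[G]$. By Witt's theorem, the representations of $q$ in $V$ form a single $\Gamma$-orbit. Fix one of them, $\iota$, and unfold. This shows that
\begin{equation}\label{eq:average}
\nu_q\text{ is an average of the translated periods }[\Orth(\iota^\perp)]g,
\end{equation}
where $g^{-1}\iota\in\Lh^2$ is primitive and congruent to $\iota_0$. The following standard lemma isolates a single period.

\begin{lemma}\label{lem:orbits}
Let $2d\mid m$. Let $z,z'$ be two primitive vectors, or two primitive pairs of vectors, in $\Lh$ with the same Gram matrix. If $z\equiv z'\bmod 2dm$, then $z'\in K(m)z$.
\end{lemma}

\begin{proof}
At $p\nmid m$ this is Witt's theorem over $\Z_p$ \cite[\S5.4]{Kit}. Let $p\mid m$, and put $s=(z'+z)/2$ and $t=(z'-z)/2$. The matrix $((t_i,s_j))$ is skew, and there are $y_i\in L_p^*$ with $(y_i,s_j)=\delta_{ij}$. The endomorphism
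\[
Z=\sum_i\big((y_i,\cdot)t_i-(t_i,\cdot)y_i\big)+\sum_{i,j}(t_i,s_j)(y_j,\cdot)y_i
\]
is skew, maps $s$ to $t$, and maps $L_p$ into $mL_p$. Hence $(1-Z)^{-1}(1+Z)$ is an isometry that is congruent to $1$ modulo $m$ and maps $z=s-t$ to $z'=s+t$.
\end{proof}

\begin{corollary}\label{cor:torus}
Let $q$ be a primitive form with $D=D(q)\notin\Ecal$. Let $\iota$ be a primitive representation of $q$ by $Q$, and let $\mathbf T=\SO(\iota^\perp)$. If $f$ is a function on $[\SO_Q]$ invariant under $K(m)\cap\SO_Q(\A_f)$, then
\[
\Big|\int_{[\mathbf T]}f-\int_{[\SO_Q]}f\Big|\ll(dm)^\star\big(\min(q)^{-1/2+\eps}+D^{-\delta}\big)\|f\|_\infty.
\]
\end{corollary}

\begin{proof}
We may assume $4d\mid m$. Take $h=2dm$ and $\iota_0=\iota\bmod h$. By \eqref{eq:average} and Lemma~\ref{lem:orbits}, $\nu_q$ agrees with the period $[\Orth(\iota^\perp)]$ on $K(m)$-invariant functions. So Theorem~\ref{thm:periods} gives the analogous claim for $\Orth(\iota^\perp)\subset\Orth_Q$.

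Extend $f$ by invariance to $\Gamma\SO_Q(\A_f)K(m)$, and by zero to the rest of $G$. This set is defined by the condition that $\det g_p$ be the same for all $p\mid m$. It therefore has the same mass for both measures, and this mass is at least $1/m$. Since $q$ is primitive, $K_p\cap\Orth(\iota^\perp)$ contains a reflection for each $p\nmid m$. Hence, modulo $K(m)$, the two measures restrict on this set to multiples of the measures on $[\mathbf T]$ and $[\SO_Q]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Take $L=\mathfrak s\Ocal$ with $Q=\nrd/\mathrm N(\mathfrak s)$, so that $d=d_B^2$. The sublattice $\mathfrak s=E\cap L$ is primitive. It carries a primitive form $q$ with $D(q)=D$ and $\min(q)=\min(\mathfrak s)$. The group $\SO_Q$ consists of the maps $x\mapsto g_1xg_2^{-1}$ with $\nrd g_1=\nrd g_2$, and $\mathbf T$ consists of those with $g_1=g_2\in E^\times$. The map $(g_1,g_2)\mapsto([g_1\mathfrak s\Ocal],[g_2\Ocal])$ on $[\SO_Q]$ is invariant under $K(d_B)\cap\SO_Q(\A_f)$. It sends the invariant measure to $\mu\otimes\mu$, because $\nrd\widehat\Ocal^\times=\widehat\Z^\times$. It sends the measure on $[\mathbf T]$ to the distribution of $([\mathfrak{as}\Ocal],[\mathfrak a\Ocal])$. Now apply Corollary~\ref{cor:torus}.
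\end{proof}

\subsection{Going beyond the second moment}\label{sec:outline}
There are about $X^{3/2}$ classes $q$ with $D\asymp X$, and $\nu_q$ is carried by about $X^{1/2}$ points. For $f\in L^2_{00}$, square root cancellation thus amounts to $\sum_q|\nu_q(f)|^2\approx X$. This leaves room for one class with $|\nu_q(f)|\asymp1$ in every discriminant.

To do better, we translate $f$ along the torus at the primes $p\asymp N$, where $N$ is a small power of $X$, and apply the Cauchy--Schwarz inequality. This bounds $\nu_q(f)^2$ by an average of Fourier coefficients of theta series of the levels $pp'$. We show that theta series of different levels are almost orthogonal on average over $q$. As a result, only $XN^{-\star}$ \emph{classes} can be bad, which is fewer than the number of discriminants.

Averaging along the torus goes back to Linnik. It is used together with Cauchy--Schwarz by Venkatesh \cite{Ve}, and for the mixing conjecture in \cite{Kim}. We treat the theta series through their Fourier--Jacobi coefficients, as Kohnen \cite{Ko} does. On the orthogonal side this means fixing a shortest vector of the representation, as in \cite[\S3]{KWY2}. Our large sieve over levels is in the spirit of Duke and Kowalski \cite{DK}.

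The trivial bound for the Petersson norms would cancel the gain from the amplifier exactly. We therefore estimate these norms by means of an identity of Kiritsis and Pioline \cite{KP}, which plays the role of a Rallis inner product formula. The Ramanujan bound then supplies the required saving.

\section{Local densities and Hecke operators}

\subsection{Consequences of the Siegel mass formula}
Let $\chi_q$ be the primitive quadratic character of the field $\Q(\sqrt{-dD})$.

\begin{lemma}\label{lem:siegel}
If $R(q)>0$, then $R(q)\gg h^{-\star}D^{1/2-\eps}L(1,\chi_q)$.
\end{lemma}

\begin{proof}
By Siegel's formula with congruence conditions \cite{Si,vdB}, $R(q)$ is an absolute constant times $d^{-1}D^{1/2}\prod_p\beta_p$. Here $\beta_p>0$ is the $p$-adic density of the primitive solutions that satisfy the congruence condition. For $p\mid h$, Hensel's lemma gives $\beta_p\geq|h|_p^{\star}$, since the differential of the Gram map at a primitive pair has cokernel killed by $2d$. For $p\nmid h$, $\beta_p$ is $p^{-5}$ times the number of injective isometries modulo $p$. By Witt's theorem these form one orbit. Counting it gives $\beta_p\gg1$ in all cases, and $\beta_p=(1+O(p^{-2}))(1-\chi_q(p)/p)^{-1}$ if $p\nmid D$.
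\end{proof}

\begin{lemma}\label{lem:SO3}
Let $2d\mid m$, and let $\Phi$ be a $K(m)$-invariant function on $[G]$ of mean zero. If $v\in gL$ is primitive and $Q(v)=a$, then
\[
\int_{[\Orth(v^\perp)]}\Phi(tg)\,dt\ll m^\star a^{-1/2+\eps}\|\Phi\|_\infty.
\]
\end{lemma}

\begin{proof}
Let $\varrho(g')$ be the number of primitive $v'\in g'L$ with $Q(v')=a$ and $g'^{-1}v'\equiv g^{-1}v\bmod 2dm$. By Lemma~\ref{lem:orbits}, the period equals $\int\Phi\varrho\big/\int\varrho$. As in Lemma~\ref{lem:siegel}, Siegel's formula gives $\int\varrho\gg m^{-\star}a^{1-\eps}$.

For $z\in L/2dmL$, consider
\[
\int_{[G]}\Phi(g')\sum_{g'^{-1}v'\equiv z}e(Q(v')\tau)\,dg'.
\]
This is a modular form of weight $2$ for a group $\Gamma_1(m')$ with $m'\ll m^\star$. The constant terms of the inner theta series at the cusps do not depend on $g'$, so it is a cusp form. The theta transformation formula bounds its Petersson norm by $O(m^\star\|\Phi\|_\infty)$. By Deligne's bound in the form of \cite[Theorem 12]{SY}, the $a$-th coefficient of such a cusp form is $O(m^\star a^{1/2+\eps})$ times its norm. M\"obius inversion now gives $\int\Phi\varrho\ll m^\star a^{1/2+\eps}\|\Phi\|_\infty$.
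\end{proof}

\subsection{Neighbors}
Let $p\nmid h$. The \emph{neighbors} of $L_p$ are the unimodular lattices that meet $L_p$ in index $p$. They correspond to the isotropic lines $\ell\subset L/pL$, and the neighbor attached to $\ell$ meets $L_p$ in the preimage of $\ell^\perp$. Their number $\deg(p)$ is $(p+1)^2$ or $p^2+1$, and $K_p\cap G^+$ permutes them transitively.

Choose a hyperbolic pair $e_1,e_2\in L_p$. Let $\alpha_p$ be the reflection that exchanges $e_1$ and $pe_2$. It exchanges $L_p$ with a neighbor. We put
\[
T_pf(g)=\int_{K_p}f(gk\alpha_p)\,dk.
\]
In what follows, $n$ is either $1$ or a product of two distinct primes not dividing $h$. We define $\alpha_n$, $K_n$ and $\deg(n)$ as products over $p\mid n$, and we put $L_n=L\cap\alpha_nL$.

Let $S$ be the set of primes dividing $hn$, and write $G=G_S\times G^S$. Let $\Pi_n$ be the span of the $G_S$-translates of those functions in $L^2_{00}$ that are invariant under $K(h)\cap\alpha_nK(h)\alpha_n$. For $u\in G$ put $\ind(u)=[L:L\cap uL]$. For $u\in G^S$, let $\beta(u)$ be the proportion of vectors in $\prod_{p\notin S}L_p$ that are primitive vectors of both $L_p$ and $u_pL_p$ for all $p\notin S$. For $\Re s>1$ define
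\[
\mathcal T(s)\Phi(g)=\int_{G^S}\beta(u)\ind(u)^{-1-s}\Phi(gu)\,du.
\]

\begin{lemma}\label{lem:hecke}
\leavevmode
\begin{enumerate}
\item[(a)] If $f\in L^2_{00}$ is $K(h)$-invariant, then $\|T_pf\|_\infty\ll h^\star p^{-1/2}\|f\|_\infty$.
\item[(b)] On $\Pi_n$, the operator $\mathcal T(s)$ continues holomorphically to $\Re s>0$. For $\Re s\geq\eps$ its $L^2$-norm is $O(h^\star n^{1/4+\eps}(1+|s|))$.
\item[(c)] We have $\int_{\Orth(V_p)}\ind(u)^{-2-\eps}du\ll|d|_p^{-\star}$ for every prime $p$, and $\int_G\ind(u)^{-3-\eps}du\ll d^\star$.
\end{enumerate}
\end{lemma}

\begin{proof}
The even Clifford algebra of $V$ is a quaternion algebra over $F=\Q[t]/(t^2-d)$, and $\SO_Q$ is its group of units of rational norm modulo rational scalars. Let $p\nmid2d$. If $p$ splits in $F$, the unimodular lattices in $V_p$ correspond to the pairs of vertices of two $(p+1)$-regular trees whose distances $i,j$ from the base points have equal parity. If $p$ is inert, they correspond to the vertices of a $(p^2+1)$-regular tree, and we let $i=j$ be the distance from the base point. There are $O(p^{i+j})$ lattices of type $(i,j)$. They meet $L_p$ in index $p^{\max(i,j)}$, and the neighbors are those of type $(1,1)$.

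This gives the local bounds in (c) for $p\nmid 2d$, with local factor $1+O(p^{-1-\eps})$ in the second integral. For $p\mid2d$ we may replace $L_p$ by a maximal lattice containing it, at the cost of a factor $O(|d|_p^{-\star})$. By the Cartan decomposition \cite{Sa}, the maximal lattices with elementary divisors $p^{\pm i_1},p^{\pm i_2}$, where $i_1\geq i_2\geq0$, number $O(p^{2i_1})$. This proves (c).

The space $[G]/\prod_{p\notin S}K_p$ is a finite union of copies of the corresponding quotient of $[\SO_Q]$, and the Hecke operators outside $S$ act on each copy separately. So it suffices to bound their eigenvalues on the irreducible constituents of $L^2([\SO_Q])$ that are not characters. Each of these occurs in the restriction of an automorphic representation of the full unit group of the quaternion algebra \cite[Ch.~4]{HS}. By the Jacquet--Langlands correspondence there are two cases.

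In the first case, the constituent comes from a Hilbert cusp form of parallel weight $2$, or from a pair of cusp forms of weight $2$ if $F=\Q\times\Q$. Such forms are tempered at every unramified prime, by Blasius \cite{Bl} and Deligne. The spherical function at type $(i,j)$ is therefore $O((i+1)(j+1)p^{-(i+j)/2})$. Since $\beta\leq\ind^{-1}$, the eigenvalue of $\mathcal T(s)$ is an Euler product with factors $1+O(p^{-1-\eps})$ for $\Re s\geq\eps$. It is thus $O(1)$.

In the second case, $F=\Q\times\Q$ and the constituent factors through one of the two factors. It then comes from a newform $\pi$ of weight $2$ and trivial character. Up to exchanging $i$ and $j$, the spherical function is $O((i+1)p^{-i/2})$, and at type $(1,1)$ it equals $\lambda_\pi(p)p^{1/2}/(p+1)$. The Euler factors are
\[
1+\lambda_\pi(p)p^{-1/2-s}+O(p^{-1-\eps})\qquad(\Re s\geq\eps).
\]
So the eigenvalue is $L(\frac12+s,\pi)$ times a holomorphic function of size $O((hn)^\eps)$. Consider the projection of $K(h)\cap\alpha_nK(h)\alpha_n\cap\SO_Q(\A_f)$ to either factor. It is maximal at $p\nmid hn$, it contains an Iwahori subgroup at $p\mid n$, and at the remaining primes it contains a principal congruence subgroup of level $O(h^\star)$. Hence $\pi$ has conductor $O(h^\star n)$, and the convexity bound gives (b).

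In both cases the eigenvalue of $T_p$ is $O(p^{-1/2})$. This gives (a), since every $K(h)$-orbit in $[G]$ has volume $\gg h^{-\star}$.
\end{proof}

\section{Theta series}

\subsection{Weights}
Let $n_0\in\{1,n\}$. Call $z\in\Lh_{n_0}$ \emph{admissible} if it is primitive in $\Lh$ and $Q(z)$ is a unit at the primes dividing $n$. A \emph{weight of type $(n,n_0)$} is a function $\Psi$ on $G\times V$ of the form
\[
\Psi(g,v)=\begin{cases}\Psi_z(g)&\text{if }z=g^{-1}v\text{ is admissible},\\0&\text{otherwise}.\end{cases}
\]
Here $\Psi_z\in\Pi_n$ is real valued, $K(hn)$-invariant and bounded by $O(n^2)$, and it depends only on $z\bmod hn\Lh$. We put $\|\Psi\|=\max_z\|\Psi_z\|_2$, and for $v\neq0$ we put
\[
\Ex\Psi(g,v)=\int_{[\Orth(v^\perp)]}\Psi(tg,v)\,dt,\qquad\widetilde\Psi=\Psi-\Ex\Psi.
\]
By Witt's theorem, $\Ex$ is the conditional expectation given $z=g^{-1}v$, with respect to each of the measures $\int_{[G]}\sum_{Q(v)=a}$. It commutes with right translations in $g$. By Lemma~\ref{lem:SO3},
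\begin{equation}\label{eq:Esmall}
\Ex\Psi(g,v)\ll(hn)^\star Q(v)^{-1/2+\eps}.
\end{equation}

\subsection{Theta components}
Put $M=hL_{n_0}$. Then $M^*/M=\Dfr\oplus\Dfr_{n_0}$, where $\Dfr=(hL)^*/hL$ and $\Dfr_{n_0}=\bigoplus_{p\mid n_0}\Dfr_p$. Each $\Dfr_p$ is a hyperbolic plane over $\mathbb F_p$, and its two isotropic lines correspond to $L_p$ and $\alpha_pL_p$.

Let $g^{-1}v$ be admissible and $Q(v)=a$. Write $w^\perp$ for the projection of $w\in V$ to $v^\perp$. For $\mu\in M^*/M$ and $r\in\Z$ define
\[
\theta^{g,v}_{\mu,r}(\tau)=\sum_{\substack{w\in V:\ g^{-1}w\in\mu+\widehat M\\(hv,w)=r}}e(Q(w^\perp)\tau).
\]
This depends only on $r\bmod2h^2a$. These functions are the components in the theta decomposition \cite[\S5]{EZ} of the Jacobi theta series of $gM$ at the vector $hv$. Therefore the vector $\theta^{g,v}=(\theta^{g,v}_{\mu,r})_{\mu,r}$ is a modular form of weight $3/2$ for the metaplectic cover of $\SL_2(\Z)$, with respect to a unitary representation
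\begin{equation}\label{eq:weil}
\rho\otimes\bigotimes_{p\mid n_0}\rho_p.
\end{equation}
Here $\rho$ acts on $\C[\Dfr\times\Z/2h^2a]$ and does not depend on $n_0$, while $\rho_p$ is the Weil representation of $\SL_2(\mathbb F_p)$ on $\C[\Dfr_p]$. We set
\[
\Theta_a(\Psi)=\int_{[G]}\sum_{Q(v)=a}\widetilde\Psi(g,v)\,\theta^{g,v}\,dg,\qquad
\|\Theta\|^2=\int_\Fcal y^{3/2}|\Theta(\tau)|^2\,d\mu(\tau).
\]

\begin{lemma}\label{lem:cusp}
The form $\Theta_a(\Psi)$ is cuspidal, and $|\Theta_a(\Psi)(\tau)|\ll(hn)^\star a^\eps(a/y)^4$.
\end{lemma}

\begin{proof}
The constant term of $\theta^{g,v}$ comes from the vectors $w\in\Q v$. It depends only on $g^{-1}v$, so it integrates to zero against $\widetilde\Psi$.

For the bound, fix $g$ and count the pairs $(v,w\bmod\Z hv)$ with $0<Q(w^\perp)\leq t$. Choose $m\ll(hn)^\star$ with $mM^*\subset L$. The bivector $v\wedge mw$ is a non-zero element of the integral lattice $\bigwedge^2gL$, of squared length at most $4m^2at$. In particular $at\gg m^{-2}$, and there are $O((m^2at)^3)$ such bivectors. Each determines a binary lattice containing $v$. By the divisor bound, this leaves $O((m^2a^2t)^\eps)$ choices for $v$, and then at most $mh$ choices for $w$. The number of pairs is thus $O((hn)^\star a^\eps(at)^4)$, and the claim follows by partial summation.
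\end{proof}

\section{Bounding Petersson norms}

The aim of this section is the following estimate.

\begin{proposition}\label{prop:norm}
For a weight $\Psi$ of type $(n,n_0)$ and $A\geq1$,
\[
\sum_{A\leq a<2A}\|\Theta_a(\Psi)\|^2\ll h^\star A^{5/2+\eps}\big(n^{1/4+\eps}n_0^{-3}\|\Psi\|^2+n^\star A^{-1/4}\big).
\]
\end{proposition}

\subsection{A theta integral in signature $(3,3)$}
Let $U$ be an even unimodular lattice of signature $(3,3)$. Fix an orthogonal decomposition of $U\otimes\R$ into definite subspaces. Write the quadratic form accordingly as $Q_+-Q_-$, and put $|\xi|^2=2Q_+(\xi)+2Q_-(\xi)$. Define
\[
\vartheta_U(\tau)=y^{3/2}\sum_{\xi\in U}e\big(Q_+(\xi)\tau-Q_-(\xi)\bar\tau\big),\qquad
W(t)=2\sum_{k\geq1}\frac{e^{-\pi k^2t}}{\pi k^2t}.
\]
The next identity is due to Kiritsis and Pioline \cite{KP}; see also \cite{OP}. We include the computation.

\begin{lemma}\label{lem:epstein}
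As $Y\to\infty$,
\[
\int_{\Fcal\cap\{y\leq Y\}}\vartheta_U\,d\mu=2\sqrt Y-2+\sum_{\mathcal M}W(\covol\mathcal M)+o(1),
\]
where $\mathcal M$ runs over the primitive totally isotropic sublattices of $U$ of rank $3$.
\end{lemma}

\begin{proof}
By the isogeny $\SL_4\to\SO(3,3)$, we may take $U=\bigwedge^2\Lambda$ for a lattice $\Lambda\subset\R^4$ of covolume one, with the wedge pairing and the standard norm. The lattices $\mathcal M$ correspond to the primitive vectors $\pm\lambda$ of $\Lambda$ and of $\Lambda^*$, and $\covol\mathcal M=|\lambda|^2$. For any Euclidean lattice let $Z(\Lambda,s)=\pi^{-s}\Gamma(s)\sum_{\lambda\neq0}|\lambda|^{-2s}$, continued meromorphically. Riemann's integral representation gives $Z(\Lambda,1)=\sum_{\mathcal M}W(\covol\mathcal M)-2$.

Write $\Lambda=\{(\lambda,\varrho(k+\varphi(\lambda))):\lambda\in\Lambda_3,\ k\in\Z\}$, where $\Lambda_3\subset\R^3$ has covolume $1/\varrho$ and $\varphi$ is linear. Poisson summation in $k$ gives
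\begin{equation}\label{eq:CS}
Z(\Lambda,1)=\frac{\pi}{3\varrho^2}+\frac{Z(\Lambda_3,\frac12)}{\varrho}+2\sum_{0\neq\lambda\in\Lambda_3}\sigma(\lambda)\frac{e^{-2\pi|\lambda|/\varrho}}{\varrho|\lambda|}\,e(\varphi(\lambda)),
\end{equation}
where $\sigma(\lambda)$ is the sum of the positive integers that divide $\lambda$ in $\Lambda_3$.

Put $\Lambda'=\varrho^{-1}\Lambda_3^*$. Poisson summation over the isotropic sublattice $(0,\varrho)\wedge\Lambda\cong\varrho\Lambda_3$ gives, for a suitable orientation of $\R^3$,
\[
\vartheta_U(\tau)=\varrho^{-2}\sum_{m_1,m_2\in\Lambda'}e^{-\pi|m_1+m_2\tau|^2/y}\,e\big(\varphi(\varrho\,m_1\times m_2)\big).
\]
We unfold according to the rank of the pair $(m_1,m_2)$. Rank zero gives the first term of \eqref{eq:CS}. Rank one gives
\[
\varrho^{-2}\int_0^Y\sum_{0\ne m\in\Lambda'}e^{-\pi|m|^2/y}\frac{dy}{y^2}+o(1)=2\sqrt Y+\varrho^{-2}Z(\Lambda',1)+o(1),
\]
and $Z(\Lambda',1)=\varrho Z(\Lambda_3,\frac12)$ by the functional equation. In rank two we have $m_1\times m_2=\lambda/\varrho$ with $0\neq\lambda\in\Lambda_3$, and each $\lambda$ arises from $\sigma(\lambda)$ orbits of $\SL_2(\Z)$. Each orbit unfolds to twice the upper half-plane, over which the Gaussian has integral $\varrho|\lambda|^{-1}e^{-2\pi|\lambda|/\varrho}$. This gives the third term of \eqref{eq:CS}.
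\end{proof}

For $u\in G$ let $\Lambda_u\subset V$ be the lattice with completion $\{z\in\widehat M^*:u^{-1}z-z\in\widehat M\}$. Let $\kappa(u)$ be its covolume with respect to $(\cdot,\cdot)$. Since $\Lambda_u\subset M^*\cap uM^*$, we have $\kappa(u)\gg(hn)^{-\star}\ind(u)$. If $z$ and $u^{-1}z$ are admissible, let $j=j(u,z)$ be the largest integer with $hz\in j\widehat\Lambda_u$. Then $j\mid h^3$, because $hz$ is primitive in $\widehat M$, $hz/j\in\widehat M^*$, and $Q(z)$ is a unit at $p\mid n$. Define
\[
\Bcal_a(\Psi,\Psi')=\int_{[G]}\sum_{Q(v)=a}\int_G\Psi(g,v)\Psi'(gu,v)\,j\,W\Big(\frac{2j\kappa(u)}{h\sqrt a}\Big)\,du\,dg,
\]
where $j=j(u,g^{-1}v)$.

\begin{lemma}\label{lem:rallis}
We have $\|\Theta_a(\Psi)\|^2=\Bcal_a(\Psi,\Psi)-\Bcal_a(\Ex\Psi,\Ex\Psi)$.
\end{lemma}

\begin{proof}
Given $(g,v)$ and $(g',v')$ with $Q(v)=Q(v')=a$, consider
\[
\mathcal U=\{(w,w')\in gM^*\times g'M^*:g^{-1}w-g'^{-1}w'\in\widehat M\}
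\]
with the form $Q(w)-Q(w')$. This lattice is even and unimodular of signature $(4,4)$. Write $(hv,hv')=j\xi_0$ with $\xi_0\in\mathcal U$ primitive. Then $U=(\mathcal U\cap\xi_0^\perp)/\Z\xi_0$ is even and unimodular of signature $(3,3)$, and $U\otimes\R$ is the sum of the real spaces $v^\perp$ and $v'^\perp$. By the definition of the theta components,
\[
y^{3/2}\langle\theta^{g,v}(\tau),\theta^{g',v'}(\tau)\rangle=j\,\vartheta_U(\tau).
\]
The lattices $\mathcal M\subset U$ correspond to the maximal isotropic subspaces of $\mathcal U\otimes\Q$ that contain $\xi_0$. These are the graphs of the elements $\gamma\in\Gamma$ with $\gamma v'=v$. Put $u=g^{-1}\gamma g'$. The graph of $\gamma$ meets $\mathcal U$ in a copy of $g\Lambda_u$ scaled by $\sqrt2$. Hence $j=j(u,g^{-1}v)$ and
\[
\covol\mathcal M=4\kappa(u)/|\xi_0|=2j\kappa(u)/(h\sqrt a).
\]

Now apply Lemma~\ref{lem:epstein} and integrate against $\widetilde\Psi(g,v)\widetilde\Psi(g',v')$. The coefficient of $2\sqrt Y-2$ is the squared length of the constant term of $\Theta_a(\Psi)$, which is zero. The sum over $v'$ and $\gamma$ unfolds the integral over $g'$ to $G$. We obtain $\|\Theta_a(\Psi)\|^2=\Bcal_a(\widetilde\Psi,\widetilde\Psi)$. The same computation shows that $\Bcal_a$ is symmetric. Finally, $\Bcal_a(\widetilde\Psi,\Ex\Psi)=0$, because in this case the integral over $u$ produces a function of $g^{-1}v$ alone.
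\end{proof}

\subsection{Summing over the index}
Give $V\otimes\A_f$ the Haar measure for which the completion of a lattice $\Lambda$ has volume $1/\covol\Lambda$. For a function $\omega$ on $\R$ put $I(\omega)=\int_{V\otimes\R}\omega(Q(v))\,dv$.

\begin{lemma}\label{lem:poisson}
Let $L',L''$ lie in the genus of $L_{n_0}$. Put $\Lambda=L'\cap L''$, $k=[L':\Lambda]$ and $m=h^3n$. Let $F$ be a function on $\Lambda/m\Lambda$ with $|F|\leq1$, and let $\omega$ be smooth and supported in $[\frac12,3]$. Then for $A\geq1$,
\[
\sideset{}{^*}\sum_{v\in\Lambda}F(v)\,\omega\Big(\frac{Q(v)}A\Big)=A^2I(\omega)\int_{\widehat\Lambda}^*F+O\big(m^\star(Ak)^{1/2+\eps}\|\omega\|_{C^6}\big),
\]
where $*$ restricts to vectors that are primitive in $L'_p$ and in $L''_p$ for all $p\nmid m$.
\end{lemma}

\begin{proof}
We may assume $\|\omega\|_{C^6}=1$. By M\"obius inversion, it suffices to treat the unrestricted sums over $j_1L'\cap j_2L''$, where $j_1,j_2$ are squarefree and prime to $m$. Write this lattice as $j\Lambda'$ with $j=\operatorname{lcm}(j_1,j_2)$.

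At each prime, $\Lambda'_p=P\cap p^{-i}P'$, where $\{P,P'\}=\{L'_p,L''_p\}$ and $i\in\{0,1\}$, with $i=0$ if $p\mid m$. Hence $Q$ is integral on $\Lambda'$, and $\covol\Lambda'=k'\covol L'$ for a divisor $k'$ of $k$. For $p\nmid m$, the dual of $\Lambda_p'$ is $P+p^iP'$, and $k'p^iP'\subset P$. So $k'Q$ is integral on this dual. For $p\mid m$ the same holds up to a denominator dividing $2dn$. Therefore every non-zero vector of $(m\Lambda')^*$ has squared length $\gg m^{-\star}/k'$.

We have to sum over vectors of $\Lambda'$ of length about $\varrho$, where $\varrho^2=A/j^2$. If $\varrho^2\geq k'$, Poisson summation gives the expected main term with an error
\[
\ll m^\star(\varrho^4/k')(k'/\varrho^2)^3\leq m^\star k'.
\]
If $\varrho^2<k'$, we bound the sum and the main term separately. By transference, the successive minima of $\Lambda'$ satisfy $\lambda_4\ll m^\star\sqrt{k'}$, and so $\lambda_1\lambda_2\lambda_3\gg m^{-\star}\sqrt{k'}$. Also $\lambda_1\geq1$. Thus both quantities are
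\[
\ll m^\star(\varrho^2+\varrho^3/\sqrt{k'}+\varrho^4/k')\ll m^\star\varrho^2.
\]
In both cases the error is $O(m^\star\min(k,A/j^2))$. Each $j$ comes from $O(j^\eps)$ pairs $(j_1,j_2)$, and the lemma follows on summing over $j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:norm}]
Fix a smooth $\omega\geq0$ that is supported in $[\frac12,3]$ and equal to $1$ on $[1,2]$. By Lemma~\ref{lem:rallis}, it suffices to bound the sums of $\Bcal_a(\Psi,\Psi)$ and of $\Bcal_a(\Ex\Psi,\Ex\Psi)$ against $\omega(a/A)$. For $\sigma>0$ we have
\begin{equation}\label{eq:mellin}
jW(jt)=\frac1{2\pi i}\int_{(\sigma)}2\Gamma(s)\zeta(2+2s)(\pi t)^{-1-s}j^{-s}\,ds\ll_\sigma t^{-1-\sigma}.
\end{equation}

We begin with $\Ex\Psi$. For fixed $g$ and $u$, Lemma~\ref{lem:poisson} shows that the number of relevant $v$ is
\[
\ll(hn)^\star\big(A^2/\ind(u)+(A\ind(u))^{1/2+\eps}\big).
\]
Use \eqref{eq:mellin} with $\sigma=1+\eps$ for the first term and with $\sigma=\frac52+2\eps$ for the second, and apply Lemma~\ref{lem:hecke}(c). The kernel then has total mass $O((hn)^\star A^{3+\eps})$. By \eqref{eq:Esmall}, the contribution of $\Ex\Psi$ is $O((hn)^\star A^{2+\eps})$, which is acceptable.

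For $\Psi$, insert the integral in \eqref{eq:mellin} with $\sigma=\frac52+2\eps$. For fixed $g$ and $u$, apply Lemma~\ref{lem:poisson} with $L'=gL_{n_0}$, $L''=guL_{n_0}$ and $\omega_s(t)=t^{(1+s)/2}\omega(t)$. The periodic function is $\Psi_z(g)\Psi_{u^{-1}z}(gu)j^{-s}$, where $z=g^{-1}v$ and $\Psi_z$ is read as $0$ if $z$ is not admissible at $S$. By Lemma~\ref{lem:hecke}(c), the error terms contribute
\[
\ll(hn)^\star A^{9/4+\eps}\int_G\ind(u)^{-3-\eps}\,du\ll(hn)^\star A^{9/4+\eps}.
\]
In the main term, $j$ depends only on the components in $S$, and outside $S$ the local factor of $\kappa$ is $\ind$. Up to a normalizing factor $O(d^\star)$, the main term is therefore
\[
\int_{(\sigma)}\Gamma(s)\zeta(2+2s)\Big(\frac h{2\pi}\Big)^{1+s}I(\omega_s)A^{(5+s)/2}
\int_{G_S}\int_{V_S}\frac{\langle\mathcal T(s)\Psi_{u^{-1}z}(\cdot\,u),\Psi_z\rangle}{\kappa(u)^{1+s}\,j^{s}}\,dz\,du\,ds.
\]
We move the contour to $\Re s=\eps$. By Lemma~\ref{lem:hecke}(b), the result is
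\[
\ll h^\star A^{5/2+\eps}n^{1/4+\eps}\|\Psi\|^2\prod_{p\in S}\mathcal I_p,\qquad
\mathcal I_p=\int_{\Orth(V_p)}\int\vol(\Lambda_{u,p})^{1+\eps}\,dz\,du.
\]
Here $\vol(L_p)=1$, and the inner integral is over those $z\in V_p$ for which $z$ and $u^{-1}z$ are admissible at $p$. The following bounds for $\mathcal I_p$ also justify the shift of contour.

For $p\mid h$, Lemma~\ref{lem:hecke}(c) gives $\mathcal I_p\ll|h|_p^{-\star}$.

Let $p\mid n$, and fix $z$. As $Q(z)$ is a unit, the unimodular lattices containing $z$ correspond to the unimodular lattices in the ternary space $z^\perp$. They are the vertices of a $(p+1)$-regular tree, and two of them at distance $i$ meet in index $p^i$. If $n_0=1$, this gives $\mathcal I_p\ll\sum_ip^ip^{-i(1+\eps)}\ll1$.

If $n_0=n$, the lattices $uM_p$ containing $z$ are the edges of this tree. There are at most $2p^i$ of them at distance $i$ from $M_p$, and these satisfy $\vol(M_p\cap uM_p)\leq p^{-i-1}$. We now average the index $[\Lambda_{u,p}:M_p\cap uM_p]$ over a coset $u\Orth(M_p)$. The map $x\mapsto(x,u^{-1}x)$ embeds $(M_p^*\cap uM_p^*)/(M_p\cap uM_p)$ in $\Dfr_p\times\Dfr_p$. Its image is isotropic for the difference of the two forms, so it has at most $p^2$ elements. The index in question is the number of these that lie on the diagonal. The group $\Orth(M_p)$ contains the diagonal torus of the pair $e_1,e_2$, which acts through $\mathbb F_p^\times$ freely on $\Dfr_p\setminus\{0\}$. Hence the index is at most $p^2$, and its average is at most $1+p^2/(p-1)\ll p$. Since $\vol\Orth(M_p)=2/\deg(p)$ and $\vol M_p=1/p$, we get
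\[
\mathcal I_p\ll p^{-2}\cdot p^{-1}\cdot p^{1+2\eps}\sum_{i\geq0}p^ip^{-(i+1)(1+\eps)}\ll p^{-3+\eps}.\qedhere
\]
\end{proof}

\section{A large sieve over levels}

Let $f\in L^2_{00}$ be real valued and $K(h)$-invariant, with $|f|\leq1$. Let $N>h$. Let $\Pcal$ be the set of primes in $(N,2N]$, and let $\Ncal$ be the set of products of two distinct primes of $\Pcal$. Put $\Phi_1=f$ and
\[
\Phi_n(g)=f(g\alpha_p)f(g\alpha_{p'})\qquad(n=pp'\in\Ncal).
\]
The average of $\Phi_n$ over $K_n\cap G^+$ is $T_pf\cdot T_{p'}f$. By Lemma~\ref{lem:hecke}(a),
\begin{equation}\label{eq:flat}
\|\Phi_n^\flat\|_\infty\ll h^\star N^{-1}\qquad(n\in\Ncal).
\end{equation}
For $n\in\Ncal\cup\{1\}$, let $\Psi_n$ be the weight of type $(n,n)$ given by
\[
(\Psi_n)_z=\deg(n)(\Phi_n-\Phi_n^\flat)\quad\text{if }z\equiv v_0\bmod h,
\]
and by $(\Psi_n)_z=0$ otherwise. Let $H_{n,a}$ be the vector of those components of $\Theta_a(\Psi_n)$ with $\mu\in\Dfr$. It vanishes if $\gcd(a,n)>1$. Write $H_{n,a}(\tau)=\sum_{t>0}\widehat H_{n,a}(t)e(t\tau)$, where $\widehat H_{n,a}(t)\in\C[\Dfr\times\Z/2h^2a]$.

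\begin{proposition}\label{prop:sieve}
For $1\leq A\leq Y$ we have
\begin{align}
\sum_{A\leq a<2A}\ \sum_{t\leq Y}|\widehat H_{1,a}(t)|^2&\ll h^\star Y^{3/2+\eps}A^{5/2},\label{eq:LS1}\\
\sum_{A\leq a<2A}\ \sum_{t\leq Y}\Big|\sum_{n\in\Ncal}\widehat H_{n,a}(t)\Big|^2&\ll h^\star Y^{3/2+\eps}A^{5/2}\big(N^{7/2+\eps}+N^\star A^{-1/40}\big).\label{eq:LS2}
\end{align}
\end{proposition}

The point is that $N^{7/2}$ is smaller than $(\#\Ncal)^2$ by a power of $N$.

\subsection{Almost orthogonality}
For $n,n'\in\Ncal$, the function $y^{3/2}\langle H_{n,a},H_{n',a}\rangle$ is invariant under $\Gamma_0(nn')$. Let $[H_{n,a},H_{n',a}]$ be the integral over $\Fcal$ of the average of its $\SL_2(\Z)$-translates.

\begin{lemma}\label{lem:orth}
We have
\[
\sum_{A\leq a<2A}\ \sum_{n,n'\in\Ncal}|[H_{n,a},H_{n',a}]|\ll h^\star A^{5/2+\eps}\big(N^{7/2+\eps}+N^\star A^{-1/4}\big).
\]
\end{lemma}

\begin{proof}
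Let $\mathbf e_0\in\C[\Dfr_p]$ be the indicator function of $0$. A partial Fourier transform identifies $\rho_p$ with the permutation representation on $\mathbb F_p^2$, and $\mathbf e_0$ with the normalized indicator function of a line. So the orbit of $\mathbf e_0$ consists of $p+1$ unit vectors with mutual inner products $1/p$. Their Gram matrix has norm $2$. Their average is
\begin{equation}\label{eq:proj}
(\mathbf 1_{\ell_1}+\mathbf 1_{\ell_2})/(p+1),
\end{equation}
where $\ell_1,\ell_2$ are the isotropic lines of $\Dfr_p$, whose indicator functions span the invariants.

By \eqref{eq:weil}, the translate of $H_{n,a}$ by $\gamma\in\SL_2(\Z)$ is obtained by contracting $\Theta_a(\Psi_n)$ with $\bigotimes_{p\mid n}\rho_p(\gamma)^{-1}\mathbf e_0$ and applying $\rho(\gamma)$. The bound on the Gram matrix gives $[H_{n,a},H_{n,a}]\ll n^{-1}\|\Theta_a(\Psi_n)\|^2$. As $\|\Psi_n\|\ll n^2$, Proposition~\ref{prop:norm} yields
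\[
\sum_a[H_{n,a},H_{n,a}]\ll h^\star A^{5/2+\eps}(N^{1/2+\eps}+N^\star A^{-1/4}).
\]
By Cauchy--Schwarz, this takes care of the $O(N^3)$ pairs with $\gcd(n,n')>1$.

If $n$ and $n'$ are coprime, we may average over $\SL_2(\mathbb F_p)$ separately for each $p\mid nn'$. Contracting $\theta^{g,v}$ with the vectors $\mathbf 1_{\ell_1}+\mathbf 1_{\ell_2}$ for $p\mid n$ gives $\sum_{n_1\mid n}\theta^{g\alpha_{n_1},v}$, where the latter theta series are formed with $M=hL$. These are right invariant under $K_n$. By \eqref{eq:proj}, $[H_{n,a},H_{n',a}]$ is therefore the Petersson product of $\Theta_a(\Psi_n^\downarrow)$ and $\Theta_a(\Psi_{n'}^\downarrow)$, where
\[
\Psi_n^\downarrow(g,v)=\prod_{p\mid n}(p+1)^{-1}\sum_{n_1\mid n}\int_{K_n}\Psi_n(gk\alpha_{n_1},v)\,dk
\]
is a weight of type $(n,1)$. Here we used that $\Ex$ commutes with right translations. We claim that
\begin{equation}\label{eq:radon}
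\|\Psi_n^\downarrow\|^2\ll h^\star N^{-1}.
\end{equation}
Given this, Proposition~\ref{prop:norm} shows that each of the $O(N^4)$ coprime pairs contributes $O(h^\star A^{5/2+\eps}(N^{-1/2+\eps}+N^\star A^{-1/4}))$, which proves the lemma.

To prove \eqref{eq:radon}, put $\Phi'=\sum_{n_1\mid n}(\Phi_n-\Phi_n^\flat)(\cdot\,\alpha_{n_1})$. For each of the $\deg(n)$ isotropic lines $\ell$ modulo $n$, choose $k_\ell\in K_n$ such that $k_\ell L_n$ is the preimage of $\ell^\perp$. For admissible $z\equiv v_0\bmod h$ we have
\begin{equation}\label{eq:down}
(\Psi_n^\downarrow)_z(g)=\prod_{p\mid n}(p+1)^{-1}\sum_{\ell\perp z}\Phi'(gk_\ell).
\end{equation}
The $L^2$-norm of the right side does not change when $z\bmod n$ is moved by $K_n$ or multiplied by a unit. The resulting orbit of an admissible $z$ has density $\gg1$ in $L/nL$. So it suffices to bound the mean square of the right side of \eqref{eq:down} over all $z\in L/nL$.

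Modulo $p$, the events $z\perp\ell$ have probability $1/p$ and are pairwise independent. As $\Phi'$ is bounded, the mean square is
\[
\ll\Big|\int_{K_n}\Phi'(gk)\,dk\Big|^2+\frac1N.
\]
The average of $\Phi_n(gk\alpha_{n_1})$ over $k\in K_n$ is either $T_pf\cdot T_{p'}f$ or $f\cdot T_pT_{p'}f$, evaluated at $g$. Now \eqref{eq:radon} follows from Lemma~\ref{lem:hecke}(a) and \eqref{eq:flat}.
\end{proof}

\subsection{Unfolding}

\begin{proof}[Proof of Proposition~\ref{prop:sieve}]
Let $H=H_{1,a}$ or $H=\sum_nH_{n,a}$. In each component, the exponents $t$ lie in a single class modulo $\Z$. By Parseval's identity,
\begin{equation}\label{eq:parseval}
\sum_{t\leq Y}|\widehat H(t)|^2\ll Y^{1/2}\int_{1/Y}^\infty\int_0^1y^{3/2}|H(\tau)|^2\,d\mu(\tau).
\end{equation}
The points of the domain of integration that are equivalent to a given $\tau\in\Fcal$ correspond to the coprime pairs $\pm(m_1,m_2)$ with $|m_1\tau+m_2|^2<Yy$. This ellipse has area $\pi Y$, so there are $O(Y)$ such pairs. For $H=H_{1,a}$, the right side of \eqref{eq:parseval} is thus $O(Y^{3/2}\|\Theta_a(\Psi_1)\|^2)$, and Proposition~\ref{prop:norm} gives \eqref{eq:LS1}.

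For \eqref{eq:LS2}, expand the square and consider the term $(n,n')$. Put $y_0=A^{19/20}$. The ellipse has diameter $O(\sqrt{Yy})$. For $y\leq y_0$, M\"obius inversion therefore shows that the number of pairs in a given class of $\mathbb P^1(\Z/nn')$ is
\[
\frac{3Y}{\pi\,\#\mathbb P^1(\Z/nn')}+O\big(N^\star(Yy_0)^{1/2}\log2Y\big).
\]
The error here is $O(N^\star Y^{1+\eps}A^{-1/40})$. For $y>y_0$ we use the bound $O(Y)$ for the number of pairs together with Lemma~\ref{lem:cusp}, noting that $\int_{y_0}^\infty y^{-1/2}(A/y)^8\,dy\ll A$. The contribution of $(n,n')$ to the double integral in \eqref{eq:parseval} is thus
\[
\frac{3Y}\pi[H_{n,a},H_{n',a}]+O\Big((hN)^\star Y^{1+\eps}\big(A^{-1/40}\|\Theta_a(\Psi_n)\|\,\|\Theta_a(\Psi_{n'})\|+A\big)\Big).
\]
Sum over $a,n,n'$, and apply Lemma~\ref{lem:orth} and Proposition~\ref{prop:norm}.
\end{proof}

\section{Amplification and proof of Theorem~\ref{thm:periods}}

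We choose a small absolute constant $\eta>0$, and then an absolute constant $\eta'>0$ that is small in terms of $\eta$. Let $X$ be large, put
\[
N=X^\eta,\qquad J=N^{1/100},
\]
and assume that $h\leq X^{\eta'}$.

\subsection{Regular discriminants}
Call $D\in(X,2X]$ \emph{regular} if
\begin{enumerate}
\item[(i)] $D$ has no divisor $k^2$ with $k>J$,
\item[(ii)] $\big|\sum_{p\in\Pcal}\big(\frac{-dD}p\big)\big|\leq\frac12\#\Pcal$, and
\item[(iii)] $L(1,\chi)\geq X^{-\eta'}$ for the character $\chi$ of $\Q(\sqrt{-dD})$.
\end{enumerate}
Condition (i) fails for $O(X/J)$ values of $D$. The sum in (ii) has second moment $O(X\#\Pcal+N^4)$, so (ii) fails for $O(X/\#\Pcal)$ values. By Tatuzawa's theorem \cite{Ta}, for each $\eps>0$ the effective bound $L(1,\chi)\gg\operatorname{cond}(\chi)^{-\eps}$ holds for all real primitive characters but at most one. So (iii) fails for $O(X^{1/2})$ values. Altogether, there are $O(X/J)$ irregular values of $D$.

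\begin{lemma}\label{lem:char}
If $D(q)$ is regular and $R(q)>0$, then $\nu_q(f^\flat)=\int_{[G]}f$ for every $K(h)$-invariant $f$.
\end{lemma}

\begin{proof}
The function $f^\flat$ is a linear combination of characters $\psi$ of $G/G^+$ that are trivial on $\Gamma$ and on $K(h)$. By \eqref{eq:average}, $\nu_q(\psi)=0$ unless $\psi$ is trivial on $\Orth(\iota^\perp)(\A_f)$. Suppose that it is.

On $\SO_Q(\A_f)$, the character $\psi$ is the composition of the spinor norm with a Dirichlet character $\chi$ of order at most $2$ that is unramified outside $h$. The spinor norms of $\SO(\iota^\perp)(\A_f)$ are the norms from $\Q(\sqrt{-dD})$, so $\chi\in\{1,\chi_q\}$. By (i), the squarefree part of $D$ exceeds $X/J^2>h$. Hence $\chi_q$ ramifies outside $h$, and $\chi=1$. So $\psi$ factors through the determinant. As $\Orth(\iota^\perp)(\A_f)$ and $G$ have the same determinants, $\psi=1$.
\end{proof}

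\subsection{Counting exceptional forms}

\begin{proposition}\label{prop:count}
Let $f\in L^2_{00}$ be real valued and $K(h)$-invariant, with $|f|\leq1$. Consider the reduced forms $q$ with $R(q)>0$ and $D(q)\in(X,2X]$ regular. All but $O(X/J)$ of them satisfy
\[
\nu_q(f)\ll h^\star\big(\min(q)^{-1/2+\eps}+J^{-1}\big).
\]
\end{proposition}

\begin{proof}
We have $-a<b\leq a=\min(q)\leq X^{1/2}$. By Lemma~\ref{lem:siegel} and (iii),
\begin{equation}\label{eq:Rlower}
R(q)\gg X^{1/2-\star\eta'}.
\end{equation}
For $n\in\Ncal\cup\{1\}$ put
\[
S_n(q)=\int_{[G]}\sum_{\iota=(v,w)}\widetilde\Psi_n(g,v)\,dg,
\]
where $\iota$ runs over those representations counted by $r(q;g)$ that have image in $gL_n$.

\emph{Removing primitivity.} Let $v$ be primitive. A representation $(v,w)$ of $q$ in $gL_n$ is imprimitive exactly when $w\in\Z v+k\,gL_n$ for some $k>1$. In that case $k^2\mid D$, so $k\leq J$. Also $\gcd(k,h)=1$, by the choice of $\iota_0$. Primitivity is automatic at the primes of $\Pcal$, so it means the same in $gL_n$ as in $gL$.

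We can write uniquely $w=kw'+ihv$ with $0\leq i<k$ and $w'\in gL_n$. The conditions on $w$ then become
\[
g^{-1}w'\equiv k^{-1}w_0\bmod h,\qquad(hv,w')=\frac{hb-2h^2ai}k,\qquad Q(w'^\perp)=\frac D{4ak^2}.
\]
By M\"obius inversion, $S_n(q)$ is a signed sum of at most $J^2$ coordinates of vectors $\widehat H_{n,a}(t)$ with $t\leq X/a$. The coordinates and the signs do not depend on $n$. The reduced form $q$ is determined by $a$, $k$, $i$, $t$ and the coordinate. Hence
\begin{equation}\label{eq:mobius}
\sum_{q:\,A\leq a<2A}\Big|\sum_{n\in\Ncal}S_n(q)\Big|^2\leq J^4\sum_{A\leq a<2A}\ \sum_{t\leq X/A}\Big|\sum_{n\in\Ncal}\widehat H_{n,a}(t)\Big|^2,
\end{equation}
and likewise with $\{1\}$ in place of $\Ncal$. We will apply Proposition~\ref{prop:sieve} with $Y=X/A\geq A$.

\emph{Forms with $a\leq X^{1/2}/N$.} By \eqref{eq:Esmall},
\[
\nu_q(f)=S_1(q)/R(q)+O(h^\star a^{-1/2+\eps}).
\]
Summing \eqref{eq:LS1} over dyadic $A\leq X^{1/2}/N$ gives $\sum_q|S_1(q)|^2\ll J^4X^{2+\star\eta'}/N$. By \eqref{eq:Rlower}, the number of $q$ with $|S_1(q)|>R(q)/J$ is $O(J^6X^{1+\star\eta'}/N)=O(X/J)$.

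\emph{Forms with $a>X^{1/2}/N$.} Regard $\nu_q$ as a probability measure on the pairs $(g,\iota)$. Let $\Pcal_q$ be the set of $p\in\Pcal$ with $p\nmid a$; it omits $O(1)$ primes. For $p\in\Pcal_q$ put
\[
F_p(g,\iota)=\sum f(gk\alpha_p),
\]
where the sum is over those neighbors $gk\alpha_pL$ of $gL$, with $k\in K_p$, that contain the image of $\iota$. They correspond to the isotropic lines in $\iota^\perp$ modulo $p$, so there are $1+\big(\frac{-dD}p\big)\leq2$ of them. Since $p^2\nmid D$, the representation $\iota$ is primitive in each of them. The substitution $g\mapsto g\alpha_p$ exchanges a lattice with its neighbor, and so
\[
\nu_q(F_p)=\Big(1+\Big(\frac{-dD}p\Big)\Big)\nu_q(f).
\]
For $n=pp'$ with distinct $p,p'\in\Pcal_q$, let $r_n(q;g)$ count the representations in $r(q;g)$ that have image in $gL_n$. Then
\begin{align*}
R(q)\,\nu_q(F_pF_{p'})&=\deg(n)\int_{[G]}\Phi_n(g)\,r_n(q;g)\,dg,\\
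\deg(n)\int_{[G]}r_n(q;g)\,dg&\leq4R(q).
\end{align*}
With \eqref{eq:Esmall} and \eqref{eq:flat}, this gives
\[
\nu_q(F_pF_{p'})=S_n(q)/R(q)+O\big(h^\star N^{-1}+(hN)^\star a^{-1/3}\big).
\]
The error term is $O(J^{-2})$ by the choice of $\eta$ and $\eta'$. Now apply the inequality $\nu_q(F)^2\leq\nu_q(F^2)$ to $F=\sum_{p\in\Pcal_q}F_p$. By (ii), and since $S_n(q)=0$ when $\gcd(a,n)>1$, we obtain
\begin{equation}\label{eq:amp}
\nu_q(f)^2\ll J^{-2}+\frac1{(\#\Pcal)^2R(q)}\Big|\sum_{n\in\Ncal}S_n(q)\Big|.
\end{equation}
In the present range, the term $N^\star A^{-1/40}$ in \eqref{eq:LS2} is bounded, provided that $\eta$ is small. So \eqref{eq:mobius} gives
\[
\sum_q\Big|\sum_{n\in\Ncal}S_n(q)\Big|^2\ll J^4N^{7/2}X^{2+\star\eta'}.
\]
By \eqref{eq:Rlower}, the last term of \eqref{eq:amp} exceeds $J^{-2}$ for at most
\[
O(J^8N^{-1/2}X^{1+\star\eta'})=O(X/J)
\]
forms $q$.
\end{proof}

\subsection{Conclusion}

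\begin{proof}[Proof of Theorem~\ref{thm:periods}]
Let $X$ be a large power of $2$. Consider all data that consist of a class of forms $Q$, a multiple $h\leq X^{\eta'}$ of $4d$, a pair $\iota_0$, and a double coset $\Gamma gK(h)$. There are $O(X^{\star\eta'})$ such data. For each of them, let $f_0$ be the indicator function of the double coset, and apply Proposition~\ref{prop:count} to $f=f_0-f_0^\flat$.

Let $\Ecal\cap(X,2X]$ consist of those $D$ that, for at least one datum, are irregular or are the discriminant of an exceptional form. Then
\[
\#(\Ecal\cap(X,2X])\ll X^{1+\star\eta'}/J\ll X^{1-\eta'}.
\]
We also include in $\Ecal$ the finitely many $D$ that are too small for this construction, and we put $\delta=\eta'$.

Let $D(q)\in(X,2X]\setminus\Ecal$. If $R(q)=0$, there is nothing to prove. After a change of basis, which changes $\iota_0$, we may assume that $q$ is reduced. We have
\[
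\nu_q(f_0)=\frac{r(q;g)}{R(q)}\int_{[G]}f_0,\qquad\int_{[G]}f_0\gg h^{-\star}.
\]
If $h\leq X^{\eta'}$, the theorem follows from Lemma~\ref{lem:char} and Proposition~\ref{prop:count}. If $h>X^{\eta'}$, then $hD^{-\delta}\gg1$, and the theorem follows from the trivial bound $\nu_q(f_0)\leq1$.
\end{proof}

\end{document}
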